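\documentclass[12pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm,mathptmx}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}\ }
\newcommand{\Teich}{\operatorname{Teich}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\g}{\mathbf{g}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\St}{\mathcal{S}}
\newcommand{\An}{\mathbb{A}}
\newcommand{\ep}{\epsilon}
\newcommand{\Tsum}{\sideset{}{'}\sum}

\begin{document}
\title{\bf Weil-Petersson geodesics: optimal bounds between geometry and combinatorics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find the optimal form of the equivalence between bounded geometry and bounded combinatorics for Weil-Petersson geodesics. In a Teichm\"uller space of complex dimension $\xi$, the least systole $\ep$ along a geodesic and its largest subsurface coefficient $K$ satisfy
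$c\,K^{-\max(1,2\xi-2)}\le \ep\le(\kappa+o(1))/K$, where $\kappa=4.692\ldots$ is explicit. Both exponents and the constant $\kappa$ are sharp for every surface. These bounds come from a two-sided estimate for the least length of each curve along the geodesic.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A Weil-Petersson geodesic in the Teichm\"uller space of a surface $S$ has ending data $\nu^\pm$, and hence a coefficient $d_Y(\nu^-,\nu^+)$ for each subsurface $Y$. Brock, Masur and Minsky \cite{BMM2} proved that the coefficients of proper subsurfaces are bounded exactly when the geodesic remains in a thick part. Both implications rest on compactness arguments, which give no explicit relation between the two bounds. Our goal is to find the optimal relation.

Let $\xi\ge1$ be the complex dimension of $\Teich(S)$. In this introduction $\g$ is a geodesic segment, ray or line, each of whose ends either is a point of a fixed thick part or has a filling ending lamination. This includes all the geodesics in the theorem of \cite{BMM2}. Let $\ep$ be the infimum of the systole along $\g$. Giving annuli complexity $0$, put
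$$K_j=1+\sup\{d_Y(\nu^-,\nu^+): Y\text{ has complexity }j\},\qquad K=\max_{0\le j<\xi}K_j .$$
The constants in $\lesssim$ and $\asymp$ depend only on $S$ and the fixed thick part.

\begin{theorem}\label{thick}{\sc (Optimal Thickness)}
We have
$$1/\ep\ \lesssim\ K_0+(K_1K_2\cdots K_{\xi-1})^2 .$$
In particular $\ep\gtrsim K^{-\max(1,\,2\xi-2)}$.
\end{theorem}

In the converse direction we determine the leading constant as well. It does not depend on $S$:
$$\kappa=4\pi\int_1^\infty\frac{d\rho}{\rho^3\sqrt{\rho^6-1}}=\frac{2\pi^{3/2}\,\Gamma(5/6)}{3\,\Gamma(4/3)}=4.692\ldots$$

\begin{theorem}\label{comb}{\sc (Optimal Combinatorial Bounds)}
If $\ep>0$, then
$$K_0\le\frac{\kappa+o(1)}{\ep}\qquad\text{and}\qquad K_j\lesssim\sqrt{\frac{\log(2+1/\ep)}{\ep}}\quad(1\le j<\xi),$$
where $o(1)$ tends to $0$ with $\ep$, uniformly in $\g$. In particular $\ep K\le\kappa+o(1)$.
\end{theorem}

These bounds are attained, and in dimension at least five so is the logarithm.

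\begin{theorem}\label{sharp}{\sc (Sharpness)}
\begin{enumerate}
\item For every $S$ and all positive integers $n_0,\dots,n_{\xi-1}$, there is a pseudo-Anosov axis with $K_j\asymp n_j$ for each $j$ and $1/\ep\asymp n_0+(n_1\cdots n_{\xi-1})^2$.
\item For every $S$ there are pseudo-Anosov axes with $\ep\to0$ and $\ep K_0\to\kappa$.
\item If $\xi\ge5$, there are a proper non-annular subsurface $W$ and segments with $\ep\to0$ and $d_W(\nu^-,\nu^+)\asymp\sqrt{\log(1/\ep)/\ep}$.
\end{enumerate}
\end{theorem}

\head{The length of a single curve.}
Behind these theorems is an estimate that needs no boundedness hypothesis. Fix a large threshold $A$, and let $[[x]]_A$ equal $x$ if $x\ge A$ and $0$ otherwise. For a curve $\gamma$ put $m_\gamma=\inf_t\ell_\gamma(\g(t))$, $D_\gamma=d_\gamma(\nu^-,\nu^+)$, and
$$H_\gamma=1+\Tsum_{\gamma\subset\partial Y}[[d_Y(\nu^-,\nu^+)]]_A,\qquad
P_\gamma=1+\Tsum_{Y\subset S\setminus\gamma}[[d_Y(\nu^-,\nu^+)]]_A .$$
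Primed sums run over non-annular subsurfaces. Note that $H_\gamma\le P_\gamma$.

\begin{theorem}\label{length}{\sc (Length Estimate)}
For every curve $\gamma$,
$$D_\gamma+H_\gamma+\frac{H_\gamma^2}{\log(2P_\gamma/H_\gamma)}\ \lesssim\ 1+\frac1{m_\gamma}\ \lesssim\ D_\gamma+P_\gamma^2 .$$
Moreover $m_\gamma D_\gamma\to\kappa$ as $D_\gamma/P_\gamma^2\to\infty$.
\end{theorem}

The two sides agree whenever $H_\gamma\asymp P_\gamma$. This always holds if $\xi\le2$, so that $1/\ep\asymp K_0+K_1^2$ when $\xi=2$. We do not obtain a formula for $m_\gamma$ when $H_\gamma$ is much smaller than $P_\gamma$, and we leave open whether the logarithm in Theorem~\ref{comb} is needed for all surfaces with $\xi=3$ or $4$.

\head{Earlier work.}
Hamenst\"adt \cite{Ham} gave another approach to the theorem of \cite{BMM2}, through Teichm\"uller geodesics, whose short curves were described by Rafi \cite{Raf}. The short curve conjecture of \cite{BMM1}, as formulated in \cite{Mod}, says that $m_\gamma$ is small exactly when $\gamma$ bounds a subsurface with a large coefficient. Modami \cite{Mod} obtained partial results for narrow ending data. Minsky and Modami \cite{MiMo} proved the conjecture under non-annular bounded combinatorics, and disproved its ``only if'' half in general. The left inequality of Theorem~\ref{length} is a quantitative form of the ``if'' half, and their examples show that $P_\gamma$ cannot be replaced by $H_\gamma$ on the right. For two-dimensional metrics of Weil-Petersson type, Gadre and Matheus \cite{GM} related the depth of a cusp excursion to its winding number up to multiplicative constants.

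Our analysis starts from Wolpert's Hessian estimates \cite{Wol3}, by which $r=\ell_\gamma^{1/2}$ obeys an equation $r''=3p^2/r^7+r^3Q$. The near conservation of $p$ is the analogue of Clairaut's relation (compare \cite{Wol4,GM}), and $Q$ corresponds to the Takhtajan-Zograf term in the expansion of Obitsu and Wolpert \cite{OW}. The difficulty is that $\gamma$ may stay short for an arbitrarily long time. We therefore bound error terms by multiples of $\ell_\gamma''$, which convexity allows us to integrate.

\head{Plan of the paper.}
Section~\ref{prelim} collects background. Section~\ref{local} studies a segment along which a given curve is short. Section~\ref{progress} shows that outside such a segment the adjacent subsurfaces make bounded progress. Section~\ref{bounds} combines these to prove Theorems~\ref{length}, \ref{thick} and~\ref{comb}, and Section~\ref{examples} proves Theorem~\ref{sharp}.

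\section{Preliminaries}\label{prelim}

Here we fix notation and state the results we use.

\head{Curves and subsurfaces.}
Curves are simple, essential and non-peripheral. Subsurfaces are connected, essential, and not pairs of pants. The complexity of a non-annular $Y$ is $\dim_{\mathbb C}\Teich(Y)$. We write $\partial Y$ for the boundary curves of $Y$ that are non-peripheral in $S$; for an annulus this is the core, which also names the annulus. A curve {\em misses} $Y$ if it can be isotoped off $Y$, and {\em cuts} $Y$ otherwise. Two subsurfaces {\em overlap} if the boundary of each cuts the other.

Each $X\in\Teich(S)$ has a pants decomposition by {\em Bers curves}, of length at most $L_S$. Adding shortest transversals gives a Bers marking. Fix a small $\ep_0<1$, below the systole of the endpoints allowed in the introduction. A curve is {\em short} if its length is at most $\ep_0$. By the collar lemma we may assume that short curves belong to every Bers pants decomposition. ``Bounded'' means bounded in terms of $S$, $\ep_0$ and any parameters named in the statement at hand.

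\head{The Weil-Petersson metric.}
The metric is negatively curved and geodesically convex, and length functions are strictly convex along geodesics \cite{Wol1}. Its completion is CAT(0). For a multicurve $\sigma$, the closed stratum $\St_\sigma$ on which $\sigma$ is pinched is convex, and is the product of the completed Teichm\"uller spaces of the components of $S\setminus\sigma$. The interior of a segment with an endpoint in $\Teich(S)$ lies in $\Teich(S)$. See \cite{DW,Wol2}.

Tangent vectors are harmonic Beltrami differentials $\mu$. By \cite{Ahl}, the Hessian of a function in the direction $\mu$ is its second derivative at $s=0$ along the path with Beltrami coefficient $s\mu$. The following estimates are from \cite{Wol3}; here $\ell=\ell_\gamma$ and $\lambda=\operatorname{grad}\ell^{1/2}$.
\begin{itemize}
\item[(W1)] $\Hess\ell(\mu,\mu)\asymp\int_{\mathbb H^2/\langle\gamma\rangle}|\mu|^2e^{-2d(\cdot,\gamma)}dA$, with universal constants.
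\item[(W2)] $2\ell\Hess\ell(\mu,\mu)\ge d\ell(\mu)^2+3\,d\ell(i\mu)^2$.
\item[(W3)] Where $\ell$ is bounded, $\|\lambda\|$ is bounded and
$$D_\mu\lambda=3\ell^{-1/2}\langle i\lambda,\mu\rangle\, i\lambda+O(\ell^{3/2}\|\mu\|).$$
\item[(W4)] $d(X,\St_\sigma)^2\le2\pi\sum_{\gamma\in\sigma}\ell_\gamma(X)$.
\end{itemize}
Estimate (W1) also holds for a primitive non-simple closed geodesic, since it has a simple lift to a finite cover \cite{Sc}.

\head{Projections.}
Let $\pi_Y(X)$ be the projection of a Bers marking to the curve complex $\CC(Y)$, and let $d_Y$ denote the diameter of the union of two projections. For a nodal surface we project a Bers pants decomposition containing the nodes. Given a geodesic $\g$ and $J=[s,t]$, write
$$d_Y(J)=d_Y(\g(s),\g(t)),\qquad \diam_Y(J)=\diam\pi_Y(\g(J)).$$
The complexes $\CC(Y)$ are Gromov hyperbolic \cite{MM1}. Disjoint curves that cut $Y$ have boundedly close projections, and a curve of bounded length on $X$ that cuts $Y$ projects boundedly close to $\pi_Y(X)$. We also need the following.
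\begin{itemize}
\item[(P1)] If every vertex of a geodesic in $\CC(S)$ cuts $Y\ne S$, its projection to $\CC(Y)$ has bounded diameter \cite{MM2}.
\item[(P2)] For each large $A$, $\ 1+d(X,X')\asymp1+\sum'_{Y\subseteq S}[[d_Y(X,X')]]_A$. This also estimates the distance between Bers pants decompositions in the pants graph \cite{Br,MM2}.
\item[(P3)] Given $X$ and $\gamma$, there is $X'$ on which $\gamma$ is a Bers curve, with $d_Y(X,X')$ bounded for all $Y$ missed by $\gamma$ \cite[\S3]{BKMM}. Hence, by (P2), a bound on $d_Y(X,\gamma)$ for all non-annular $Y\subseteq S$ cut by $\gamma$ gives a bound on $d(X,\St_\gamma)$.
\item[(P4)] If $\ell_\gamma\ge c>0$ along a segment $J$ of length at most $T$, then $d_\gamma(J)$ is bounded in terms of $c$ and $T$ \cite[\S4]{Mod}.
\end{itemize}

\begin{lemma}\label{count}
Let $n_j\ge1$, and suppose that $d_Y(X,X')\le n_j$ whenever $Y\subset S\setminus\gamma$ has complexity $j\ge1$. Then $\sum'_{Y\subset S\setminus\gamma}[[d_Y(X,X')]]_A\lesssim n_1\cdots n_{\xi-1}$.
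\end{lemma}

\begin{proof}
By (P3) we may work with two markings of a component $W$ of $S\setminus\gamma$. Join them by a hierarchy \cite{MM2}. Every $Y$ with a large coefficient supports a geodesic of the hierarchy, and a geodesic whose domain has complexity $j$ has length $O(n_j)$. Every non-annular domain other than $W$ is a complementary component of a simplex in a geodesic with a larger domain. By downward induction there are $O(n_{j+1}\cdots n_{\xi-1})$ domains of complexity $j$.
\end{proof}

\head{Ending data.}
The ending datum at an endpoint is a Bers marking. At an open end it is the ending lamination of \cite{BMM1}, which fills if the end stays in a thick part. When the lamination fills, Bers curves at suitable times converge to it in the boundary of $\CC(S)$ \cite{Kla}. So for $\g$ as in the introduction and any curve $\gamma$, (P1) provides a compact interval $I$, containing all times at which $\gamma$ is short, such that
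\begin{equation}\label{ends}
d_Y(I)=d_Y(\nu^-,\nu^+)+O(1)\quad\text{for all $Y$ missed by $\gamma$.}
\end{equation}

\section{Geometry near a short curve}\label{local}

In this section $\g\colon I\to\Teich(S)$ is a segment of length $T$ along which $\gamma$ is short. Put
$$\ell=\ell_\gamma\circ\g,\qquad m=\min_I\ell,\qquad a=-d\ell_\gamma(i\g'),\qquad\Theta=\int_I\frac{\pi a}{\ell^2}\,dt .$$
Since $a'=-\Hess\ell_\gamma(\g',i\g')$, estimates (W1) and (W2) give
\begin{equation}\label{a}
\ell'^2+a^2\lesssim\ell\ell'',\qquad |a'|\lesssim\ell''.
\end{equation}
Define $Q$ by $2\ell\ell''=\ell'^2+3a^2+4\ell^3Q$. Then $0\le Q\lesssim1$ by (W2) and (W3). With $r=\sqrt\ell$ and $p=\ell a/2$, the definition reads
\begin{equation}\label{ode}
r''=3p^2/r^7+r^3Q .
\end{equation}
We will prove two propositions.

\begin{proposition}\label{periods}
The interval $I$ can be cut into
$$N\lesssim\min\left\{\frac1m,\ \sqrt{\frac{\log(2+T\sqrt m)}{m}}\right\}$$
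intervals, on each of which $\diam_Y$ is bounded for every non-annular $Y$ with $\gamma\subset\partial Y$. Moreover $d_\gamma(I)=|\Theta|+O(N)$ and $|\Theta|\lesssim1/m$.
\end{proposition}

\begin{proposition}\label{twist}
Consider a sequence of such segments, with $\ell=\ep_0$ at both endpoints and $m\to0$. Then
\begin{enumerate}
\item $\limsup m|\Theta|\le\kappa$;
\item if $mT^2\to0$, then $m|\Theta|\to\kappa$;
\item if $m\int_I\dist(t,\partial I)\,Q\,dt\to0$, then $\liminf m|\Theta|\ge\kappa/2$.
\end{enumerate}
\end{proposition}

\subsection{Variations in the annular cover}

Identify the universal cover of $\g(t)$ with the strip $\{w=x+iy:0<y<\pi/\ell\}$, so that $\gamma$ acts by $w\mapsto w+1$. The hyperbolic metric is $\ell|dw|/\sin\ell y$. Fix points $u^-$ and $u^+$ of the circle at infinity, on the bottom and top of the strip. We call
$$\theta=\re w(u^+)-\re w(u^-)$$
a {\em twist function} on $\Teich(S)$. A change of hyperbolic structure moves each boundary line by a homeomorphism commuting with unit translation. So the increments of two twist functions differ by at most $2$. A shortest transversal has bounded twisting relative to the vertical segments \cite{Min}, and therefore $d_\gamma(X,X')=|\theta(X)-\theta(X')|+O(1)$ when $\gamma$ is short on $X$ and $X'$.

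\begin{lemma}\label{var}
Put $q=\ell''/\ell^2$. Choose a pair of pants adjacent to each side of $\gamma$. There are a twist function $\theta$ and closed geodesics $\eta^\pm$, depending only on these pants, such that the following hold at all times when their boundary lengths are at most $L_S+2$.
\begin{enumerate}
\item If $b=(\cosh\frac12\ell_\beta)'$ for a boundary curve $\beta$ of the pants, or if $b=\theta'-\pi a/\ell^2$, then $b^2\lesssim q$ and $|b'|\lesssim q$.
\item The lengths of $\eta^\pm$ are bounded, and $Q\lesssim\ell_{\eta^-}''+\ell_{\eta^+}''$.
\item $p'=o(\ell\ell'')$, uniformly as $\ell\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\An$ be the quotient of the strip by $\gamma$. Integrals and norms on $\An$ refer to $dx\,dy$. The velocity $\g'(t)$ is a differential $\mu=\bar\varphi\,\ell^{-2}\sin^2\ell y$ with $\varphi$ holomorphic. As $\sin\ell y=\operatorname{sech}d(\cdot,\gamma)$, estimate (W1) says that $\|\mu\|_2^2\asymp q$.

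Let $w_s$ be the quasiconformal map with coefficient $s\mu$ onto a strip of height $\pi/\ell_s$, commuting with unit translation, and normalized so that $w_s-w$ has mean zero on the bottom. It depends smoothly on $s$ in a Sobolev space $W^{1,2+c}(\An)$, $c>0$ \cite{AB}. Its first two derivatives $V_1,V_2$ at $s=0$ satisfy
$$\bar\partial V_1=\mu,\qquad\bar\partial V_2=2\mu\,\partial V_1 .$$
Their imaginary parts are constant on each boundary circle. By Stokes' theorem the Jacobian of $V_1$ has integral zero, so $\|\partial V_1\|_2=\|\mu\|_2$ and $\|\bar\partial V_2\|_1\lesssim q$.

The mean of $V_j$ over the circle at height $y$ is
\begin{equation}\label{mean}
\langle V_j\rangle(y)=-2i\int_{\An\cap\{\im w<y\}}\bar\partial V_j .
\end{equation}
The difference $V_j-\langle V_j\rangle$ is real on $\partial\An$, so it extends by repeated reflection to $\mathbb C/\mathbb Z$. It is then the convolution of its $\bar\partial$-derivative with the integrable kernel $\cot\pi w+i\operatorname{sign}y$. Thus $\|V_1-\langle V_1\rangle\|_2\lesssim\sqrt q$ and $\|V_2-\langle V_2\rangle\|_1\lesssim q$. On a fixed compact subset of the half-plane $y>0$, every derivative of $\mu$ is $O(\sqrt q)$, because $\varphi$ is holomorphic. Interior estimates for $\bar\partial$ now give, on such a set,
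\begin{equation}\label{interior}
V_1=O(\sqrt q),\qquad V_2=O(q).
\end{equation}
Here and below $\ep_0$ is taken small in terms of $L_S$, which determines the compact set that we use.

{\em Part (1).} Let $\gamma$ and $h$ generate the group of the pants on the bottom side, with $h$ and $\gamma h$ representing its other boundary components. The complement of the standard collars in these pants has bounded diameter. So $h$ moves some point $o$ of height $1$ a bounded distance, and after a translation $o=i$. The coordinate $\zeta=(e^{\ell w}-1)/\ell$ takes the strip to the upper half-plane. In it $h$ has a bounded matrix $(h_{jk})$, and $\gamma$ is within $O(\ell)$ of $\zeta\mapsto\zeta+1$. J\o rgensen's inequality gives $|h_{21}|\ge1/2$.

The deformed element $h_s$ is a smooth function of $\ell_s$ and of the values of $w_s$ at three points near $o$ and at their images under $h$. By (\ref{a}) and (\ref{interior}), its first and second derivatives are $O(\sqrt q)$ and $O(q)$. The same therefore holds for the traces of $h$ and $\gamma h$. Let $u^-=h(\infty)$, in the coordinate $\zeta$. The same bounds hold for
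$$w_s(u^-)=\ell_s^{-1}\log\big(1+\ell_s\,h_s(\infty)\big),$$
since $h(\infty)=h_{11}/h_{21}$ is bounded and this expression is smooth across $\ell_s=0$.

Define $u^+$ in the same way on the top. It obeys the same bounds once we subtract the mean of $w_s-w$ over the top. Hence (\ref{mean}) gives
$$\theta'=2\im\int_\An\mu+O(\sqrt q),\qquad\theta''=O(q).$$
The horizontal mean of $\mu$ is $\mu_0=c\sin^2\ell y$ for some $c\in\mathbb C$, so $\int_\An\mu=\pi c/2\ell$. The imaginary part of (\ref{mean}) gives $(\pi/\ell)'=-2\re\int_\An\mu$. Applying this to $\mu$ and $i\mu$ we find $c=(\ell'+ia)/\ell$, so that $2\im\int_\An\mu=\pi a/\ell^2$. Finally $(a/\ell^2)'=O(q)$ by (\ref{a}). This proves (1).

{\em Part (2).} By (\ref{mean}), the Hessian of $\pi/\ell$ is
$$B(\mu,\mu)=-4\re\int_\An\mu\,\partial V_1 .$$
This formula defines a bounded real symmetric form on all of $L^2(\An)$, invariant under horizontal translations. Split $\mu=\mu_0+\mu_++\mu_-$ according to the sign of the Fourier mode in $x$; the $n$th mode is a multiple of $e^{2\pi inx}e^{2\pi ny}\sin^2\ell y$. By invariance, multiples of $\mu_0$ are $B$-orthogonal to the nonzero modes. For $\mu_0$ we have $\partial V_1=-\mu_0$, so
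$$B(\mu_0,\mu_0)=\frac{3\pi}{2\ell}\re c^2,\qquad B(\mu_0,i\mu_0)=-\frac{3\pi\ell'a}{\ell^3}.$$
The definition of $Q$ says that $(\pi/\ell)''=B(\mu_0,\mu_0)-2\pi Q$. Hence $Q\lesssim\|\mu-\mu_0\|_2^2$.

Each nonzero mode has a definite fraction of its mass at heights within $1$ of $\partial\An$. So it suffices to bound the mass of $\mu$ there. Let $\eta^-=\gamma h^{-1}$. This figure-eight geodesic has length $\asymp1$, and its axis passes boundedly close to $o$. By (W1),
$$\int_{\An\cap\{y<1\}}|\mu|^2\,dx\,dy\lesssim\int_{\mathbb H^2}|\mu|^2e^{-2d(\cdot,o)}dA\lesssim\ell_{\eta^-}''.$$
The top is treated in the same way.

{\em Part (3).} By translation invariance, the complex bilinear part of $B$ pairs mode $n$ only with mode $-n$. So $B(\mu_+,i\mu_+)=B(\mu_-,i\mu_-)=0$. Up to errors of norm $o(\sqrt q)$, the differentials $\mu_+$ and $\mu_-$ are supported in the top and bottom thirds of $\An$. On nonzero modes, $\partial V_1$ is the convolution of the reflected coefficient with $-\pi/\sin^2\pi w$, which decays exponentially in $|y|$. Hence $B(\mu_\pm,i\mu_\mp)=o(q)$, and
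$$(\pi a/\ell^2)'=B(\mu,i\mu)=-3\pi\ell'a/\ell^3+o(q).$$
This says that $(\ell a)'=o(\ell^3q)$.
\end{proof}

\subsection{Proof of Proposition~\ref{periods}}

The point of the next lemma is that its conclusion does not involve the length of the interval.

\begin{lemma}\label{scale}
Let $f$ be convex and monotone on an interval, with total variation $\Delta$. If $|b'|\le f''$ and $b^2\le sf''$, then $\int|b|\le3\Delta+2\sqrt{s\Delta}$.
\end{lemma}

\begin{proof}
Say $f$ increases on $[0,T]$. Then $f'(T/2)\le2\Delta/T$, so $f''(t_0)\le4\Delta/T^2$ for some $t_0\le T/2$. Now integrate
$$|b(t)|\le|b(t_0)|+|f'(t)-f'(t_0)|\le2\sqrt{s\Delta}/T+f'(t)+2\Delta/T .\qedhere$$
\end{proof}

Let $J$ be an interval on which $\ell$ is monotone with values in $[s,2s]$. By (\ref{a}) and Lemma~\ref{scale}, $\int_J|a|\lesssim s$. Summing over dyadic values gives
\begin{equation}\label{tail}
\int_{\{\ell\ge s\}}\frac{|a|}{\ell^2}\,dt\lesssim\frac1s,
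\end{equation}
so $|\Theta|\lesssim1/m$.

Next we bound $\int_J\sqrt{\ell''}$. Where $|\ell'|\ge s^{3/2}$, the bound $Q\lesssim1$ gives $\sqrt{\ell''}\lesssim(|\ell'|+|a|)/\sqrt s$, whose integral is $O(\sqrt s)$. Over the rest of $J$,
$$\Big(\int\sqrt{\ell''}\Big)^2\le\int\big(|\ell'|+s/T\big)\int\frac{\ell''}{|\ell'|+s/T}\le2s\log(1+T\sqrt s).$$
Since $\sqrt q\le\sqrt{\ell''}/s$ on $J$, summing over $s=2^km$ yields
\begin{equation}\label{rootq}
\int_I\sqrt q\,dt\lesssim\sqrt{\log(2+T\sqrt m)/m}.
\end{equation}

Fix a small $\delta$. Call an interval a {\em period} if $\int\sqrt q\le\delta$ over it, or if $\ell$ is monotone on it and $1/\ell$ varies by at most $\delta$. By (\ref{rootq}) we can cut $I$ into $N$ periods, with $N$ as in the proposition.

On a period, apply Lemma~\ref{var}(1) to the Bers pants adjacent to $\gamma$ at the initial time. As long as their boundary lengths remain at most $L_S+2$, each function $b$ of that lemma satisfies $\int|b|\lesssim\sqrt\delta$. This is immediate for the first kind of period. For the second kind, $\ell$ is comparable to a constant $s$, and we use Lemma~\ref{scale} with $f$ a multiple of $\ell/s^2$. If $\delta$ is small, the lengths therefore never reach $L_S+2$, and the estimate holds on the whole period.

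Every non-annular $Y$ with $\gamma\subset\partial Y$ is cut by a boundary curve of one of these pants, so $\diam_Y$ is bounded on the period. Also the increment of any twist function over the period is $\int\pi a/\ell^2+O(1)$. Summing over the periods completes the proof.\qed

\subsection{Proof of Proposition~\ref{twist}}

Let $r$ take its minimum $r_0=\sqrt m$ at $t_0$, and put $p_0=p(t_0)$. Let $t_+$ be the right endpoint of $I$, and let $\Theta_+$ be the contribution of $[t_0,t_+]$ to $\Theta$. Fix a large $M$, and let $t_1>t_0$ satisfy $r(t_1)=Mr_0$. The terms $o(\cdot)$ below may depend on $M$.

On $[t_0,t_1]$, integrating Lemma~\ref{var}(3) gives $p=p_0+o(r_0^3r')$. Since $\pi a/\ell^2=2\pi p/r^6$, this and (\ref{tail}) give
\begin{equation}\label{half}
m\Theta_+=2\pi m\,p_0\int_{t_0}^{t_1}\frac{dt}{r^6}+o(1)+O(M^{-2}).
\end{equation}
By (\ref{ode}),
$$\frac{d(r'^2)}{dr}=(1+o(1))\frac{6p_0^2}{r^7}+2r^3Q+o\Big(\frac{r'^2}{r}\Big).$$
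Put $G=(r_0^{-6}-r^{-6})^{1/2}$ and $\Phi(t)=\int_{t_0}^tr^3Q$. Since $Q\ge0$ and $\int dr/r=\log M$, integrating this linear equation gives
$$r'^2=(1+o(1))\Big(p_0^2G^2+2\int_{t_0}^tr^3Q\,r'\Big).$$
The last integral lies between $0$ and $r'\Phi$, because $r'$ increases. Thus
\begin{equation}\label{speed}
(1-o(1))\,|p_0|G\le r'\le(1+o(1))\,(|p_0|G+2\Phi).
\end{equation}
Now $2\pi m\int_{r_0}^\infty dr/(r^6G)=\kappa/2$. So the left inequality and (\ref{half}), with $M\to\infty$, give $\limsup m|\Theta_+|\le\kappa/2$.

Suppose that $m\int_{t_0}^{t_+}(t_+-t)Q\,dt\to0$. Then $\int_{t_0}^{t_1}\Phi\,dt=o(r_0)$. Divide the right inequality of (\ref{speed}) by $r^6G$, and integrate over the times when $(1+1/M)r_0\le r\le Mr_0$. The term containing $\Phi$ contributes $o(1/m)$. Letting $M\to\infty$, we obtain $m|\Theta_+|\to\kappa/2$.

The same holds to the left of $t_0$, and both main terms in (\ref{half}) have the sign of $p_0$. This proves (1). The supposition holds for both halves in case (2), and for the shorter half in case (3).\qed

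\section{Subsurface progress implies short boundary}\label{progress}

To apply Section~\ref{local} we must compare the coefficients of the ending data with those of the interval on which a curve is short.

\begin{theorem}\label{tame}
There is a $B$ such that every segment $\g\colon I\to\Teich(S)$ has these properties.
\begin{enumerate}
\item If $\gamma\subset\partial Y$ and $\ell_\gamma\ge\ep_0$ on a subinterval $J$, then $d_Y(J)\le B$.
\item If $Y\subseteq S$ is non-annular, then $\diam_Y(I)\le d_Y(I)+B$.
\end{enumerate}
\end{theorem}

We assume the theorem for all surfaces of smaller complexity. Call a segment {\em $B$-tame} if it satisfies (1), and call a family {\em uniformly tame} if one $B$ serves for all its members. Segments of bounded length are uniformly tame by (P2) and (P4), and a union of $n$ $B$-tame intervals is $nB$-tame. We will treat segments near a stratum, then thin segments, and then all segments.

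The {\em shadow} of a segment is its set of Bers curves. A {\em chord} is a geodesic of $\CC(S)$ joining Bers curves of its endpoints. For $Y\ne S$, let $I_Y$ be the interval on which all of $\partial Y$ is short. On a $B$-tame segment, $\diam_Y$ is bounded on each component of $I\setminus I_Y$, by convexity of lengths.

\begin{lemma}\label{conseq}
A $B$-tame segment satisfies Theorem~\ref{tame}(2), with a constant depending on $B$. If the shadow of a subinterval $J$ stays at distance at least $10$ from a chord of the segment, then $|J|\lesssim1+d_S(J)$, again with a constant depending on $B$.
\end{lemma}

\begin{proof}
Let $Y\ne S$ be non-annular. By (W4) and CAT(0) convexity, $\g|_{I_Y}$ stays boundedly close to a geodesic in the open stratum of $\partial Y$. Its $Y$-coordinate is a geodesic of $\Teich(Y)$, so induction gives (2) for $Y$.

Let $J$ be as stated. If $I_Y$ meets $J$, then every vertex of the chord cuts $Y$, and $\diam_Y(I)$ is bounded by (P1) and the previous paragraph. Otherwise $\diam_Y(J)$ is bounded by tameness. So (P2) gives the bound on $|J|$.

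Thus the excursions of the shadow away from the chord are uniform quasi-geodesics with endpoints near the chord. By hyperbolicity they stay near it, which gives (2) for $S$.
\end{proof}

It remains to show that all segments are uniformly tame. We use the following criterion.

\begin{lemma}\label{criterion}
A family of segments closed under passing to subsegments is uniformly tame, provided that
\begin{itemize}
\item[(i)] for each $k$, the members with $d_S(I)\le k$ are uniformly tame, and
\item[(ii)] for some $D$, each chord of a member lies within $D$ of its shadow.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\gamma\subset\partial Y$ and $\ell_\gamma\ge\ep_0$ on $I=[a,b]$. If no vertex of a chord is within $D+5$ of $\gamma$, apply (P1). Otherwise take the first and last such vertices, and times $s,t$ with Bers curves within $D$ of them. We take $s=a$ or $t=b$ if the vertex is the corresponding end of the chord. Then (P1) bounds $d_Y(\g(a),\g(s))$ and $d_Y(\g(t),\g(b))$. As $d_S(\g(s),\g(t))$ is bounded, (i) bounds $d_Y(\g(s),\g(t))$.
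\end{proof}

If $\xi=1$, shadows are uniform quasi-geodesics by (P2), so (i) and (ii) hold for all segments. We now assume $\xi\ge2$.

\subsection{Segments near a stratum}

An {\em $R$-interval} is one on which $\g$ stays within $R$ of $\St_\beta$ for some curve $\beta$.

\begin{lemma}\label{near}
For each $R$, the $R$-intervals are uniformly tame.
\end{lemma}

\begin{proof}
Let $\gamma\subset\partial Y$ and $\ell_\gamma\ge\ep_0$ on $J$. By (W3) there is $c>0$ such that $\ell_\gamma\ge\ep_0$ implies $d(\cdot,\St_\gamma)\ge4c$. The function $f=d(\g,\St_\gamma)$ is convex.

We first show that for each $R'$, $d_Y(J)$ is bounded if $f\le R'$ on $J$. Cutting $J$ into boundedly many pieces, we may assume $\max f-\min f<c$. Move each endpoint along its shortest path toward $\St_\gamma$, until it is at distance $2c$. By (P2) and (P4) this changes $\pi_Y$ boundedly. The curve $\gamma$ is short along the segment joining the new endpoints. If $d_Y(J)$ were very large, Proposition~\ref{periods} and (W4) would give a point of that segment within $c$ of $\St_\gamma$. By CAT(0) convexity this point is within $\max f-2c$ of $\g(J)$. Then $\min f\le\max f-c$, a contradiction.

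Now let $J$ be an $R$-interval for $\beta$. By the previous paragraph we may assume that $f\ge R'$ on $J$, with $R'$ much larger than $R$. The segment stays within $R+1$ of a geodesic $\mathbf h$ in the open stratum of $\beta$. Bers pants decompositions of corresponding endpoints are joined by paths of bounded length in the pants graph, and no vertex of these paths contains $\gamma$. So corresponding endpoints have boundedly close projections to $Y$.

If $\beta$ cuts $Y$, we are done. Otherwise $Y$ lies in a component $W$ of $S\setminus\beta$. Since $\gamma\neq\beta$, the curve $\gamma$ is non-peripheral in $W$, and $\ell_\gamma\ge1$ along $\mathbf h$ by (W4). Apply induction to the $W$-coordinate of $\mathbf h$.
\end{proof}

\subsection{Thin segments}

A segment is {\em $\delta$-thin} if the systole is at most $\delta$ at each of its points.

\begin{lemma}\label{onecurve}
Given $T$ there is $\delta$ such that on each $\delta$-thin segment of length at most $T$, a single curve is short throughout.
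\end{lemma}

\begin{proof}
By (W3), a curve of length at most $\ep_0/4$ stays short for a definite time $c$. So we may assume the segment contains an interval of length $c$. At most $\xi$ curves reach length $\delta$ there, so one of them has length $\ell\le\delta$ on an interval of length $c/\xi$. At some time of that interval $\ell''\lesssim\delta$. For this curve put $r=\sqrt\ell$ and $E=(\langle\lambda,\g'\rangle^2+\langle i\lambda,\g'\rangle^2)^{1/2}$. By (W2), $r+E\lesssim\sqrt\delta$ at that time. While the curve is short, (W3) gives $|r'|\le E$ and $|E'|\lesssim r^3$, since its main term only rotates the pair of inner products. Gronwall's inequality finishes the proof.
\end{proof}

\begin{lemma}\label{cover}
Given $k$ there is $\delta$ such that the $\delta$-thin segments with $\diam_S\le k$ are uniformly tame.
\end{lemma}

\begin{proof}
Let $n_R(J)$ be the least number of $R$-intervals covering $J$. Choose $R_0$ so that intervals of length at most $1$, and intervals on which one curve is short, are $R_0$-intervals. For $R\ge R_0$, lengthening $J$ by at most $1$ raises $n_R(J)$ by at most $1$.

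Let $\mathcal A$ be a set of at most $k+1$ curves. For $\alpha\in\mathcal A$, let $F_\alpha(J)$ be the possibly empty or disconnected surface filled by the curves that do not cross $\alpha$ and are short at some time in $J$. Define its rank to be the greatest length of a strictly increasing chain of such filled surfaces from $\emptyset$ to it. Let $\Psi(J)$ be the sum of these ranks over $\alpha\in\mathcal A$. It is monotone in $J$ and bounded in terms of $k$. Consider intervals $J$ with this property:
\begin{equation}\label{star}
\text{every subinterval $J'$ with $\Psi(J')=0$ is an $R_0$-interval.}
\end{equation}

{\em Claim. There are $R_j,N_j$ such that (\ref{star}) and $\Psi(J)\le j$ imply $n_{R_j}(J)\le N_j$.}

This is clear for $j=0$. Suppose $\Psi(J)=j+1$. Cut $J$ into consecutive intervals $J_1,\dots,J_l$ with $n_{R_j}(J_i)\le N_j+1$, and equality for $i<l$. We may assume $l\ge4$. By induction $\Psi(J_i)=j+1$ for $i<l$, so $F_\alpha(J_i)=F_\alpha(J)$ for every $\alpha$. Choose $\alpha$ with $F_\alpha(J)$ nonempty. This surface is missed by $\alpha$, so it has an essential boundary curve $\beta$.

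Let $t$ be the common endpoint of $J_i$ and $J_{i+1}$, where $i\le l-2$. Let $Z\subseteq S$ be non-annular and cut by $\beta$. Then $Z$ is cut by one of the curves defining $F_\alpha(J_i)$, and this curve does not cross $\beta$. So $d_Z(\g,\beta)$ is bounded at some time in $J_i$, and likewise at some time in $J_{i+1}$. By Lemmas~\ref{near} and~\ref{conseq}, $d_Z(\g(t),\beta)$ is bounded in terms of $R_j$ and $N_j$. By (P3), so is $d(\g(t),\St_\beta)$. By convexity $J_2\cup\dots\cup J_{l-2}$ is an $R_{j+1}$-interval for a suitable $R_{j+1}\ge R_j$. The claim follows with $N_{j+1}=3N_j+4$.

Let $R,N$ be the constants for the largest possible value of $\Psi$. By Lemma~\ref{near} it suffices to show that our segments have $n_R\le N$. If not, take a subinterval $J$ with $n_R(J)=N+1$. It is tame with a constant depending only on $k$. Let $\mathcal A$ be the vertex set of a chord of $J$, and let $J'\subset J$ have $\Psi(J')=0$.

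Suppose $d_Y(J')$ were very large for a non-annular $Y\ne S$. Then $\partial Y$ would be short at some time in $J'$. By Lemma~\ref{conseq} and (P1), some $\alpha\in\mathcal A$ would miss $Y$. This contradicts $\Psi(J')=0$. So (P2) bounds $|J'|$ in terms of $k$. For small $\delta$, Lemma~\ref{onecurve} now gives (\ref{star}), and the claim gives the contradiction $n_R(J)\le N$.
\end{proof}

\begin{lemma}\label{thin}
For some $\delta>0$, the $\delta$-thin segments are uniformly tame and satisfy condition (ii) of Lemma~\ref{criterion}.
\end{lemma}

\begin{proof}
Take a $\delta$-thin segment with $\diam_S\le k$, where $\delta$ is small in terms of $k$. By Lemmas~\ref{cover} and~\ref{conseq}, each excursion of the shadow to distance $10$ or more from a chord lasts a time bounded in terms of $k$. After decreasing $\delta$, one curve is short throughout the excursion, by Lemma~\ref{onecurve}. So the shadow lies within $D_0$ of the chord, where $D_0$ {\em does not depend on $k$}.

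Fix $k$ much larger than $D_0$, and the corresponding $\delta$. Cut any $\delta$-thin segment into pieces with $k/4\le\diam_S\le k/3$, allowing the last to be smaller. Choose Bers curves $x_i$ at the cut points. Apart from the last piece, we have $d_S(x_i,x_{i+1})\ge k/4-2D_0-O(1)$, and the Gromov products $(x_{i-1}|x_{i+1})_{x_i}$ are at most $D_0$. By hyperbolicity, the broken geodesic through the $x_i$ is a uniform quasi-geodesic. This gives (ii). It also bounds the number of pieces in terms of $d_S(I)$, which with Lemma~\ref{cover} gives (i). Now apply Lemma~\ref{criterion}.
\end{proof}

\subsection{The general case}

The next lemma exploits the definite curvature of the thick part, in the spirit of \cite{BMM1,Ham}.

\begin{lemma}\label{thicktime}
For each $\delta$, the time during which a segment has systole at least $\delta$ is $O(1+d_S(I))$.
\end{lemma}

\begin{proof}
Call such times thick. Let $\alpha_0,\dots,\alpha_k$ be a chord. Choose $Z_0,\dots,Z_{k+1}\in\Teich(S)$ so that $\ell_{\alpha_i}<\delta/2$ at $Z_i$ and $Z_{i+1}$, and so that $Z_0$ and $Z_{k+1}$ are boundedly close to the endpoints. Let the convex function $f_i=d(Z_i,\g)$ have its minimum at $s_i$. It suffices to bound the thick time between $s_i$ and $s_{i+1}$.

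At a thick time $t$, a ball of definite radius about $\g(t)$ has systole at least $\delta/2$, so its curvature is bounded above by a negative constant. Hessian comparison gives $f_j''\gtrsim1-f_j'^2$ for $j=i,i+1$.

On this ball $\Hess\ell_{\alpha_i}\asymp\ell_{\alpha_i}\langle\,,\rangle$ and $\|d\ell_{\alpha_i}\|\lesssim\ell_{\alpha_i}$ \cite{Wol3}. Along the geodesic from $\g(t)$ to $Z_j$, the convex function $\ell_{\alpha_i}$ is still decreasing on leaving the ball. So its initial derivative is at most $-c\|d\ell_{\alpha_i}\|$ for a definite $c>0$. The angle at $\g(t)$ between the directions to $Z_i$ and $Z_{i+1}$ is therefore bounded away from $\pi$.

Between $s_i$ and $s_{i+1}$ the derivatives $f_i'$ and $f_{i+1}'$ have opposite signs, so they cannot both have modulus near $1$. Thus $f_i''+f_{i+1}''\gtrsim1$ at the thick times there. The integral of $f_i''+f_{i+1}''$ is at most $4$.
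\end{proof}

\begin{proof}[Proof of Theorem~\ref{tame}]
Take $\delta$ from Lemma~\ref{thin}. Cut $I$ into unit intervals and a remainder, and merge consecutive ones that are $\delta$-thin. The resulting pieces $I_1,\dots,I_n$ are uniformly tame and satisfy (ii). By Lemma~\ref{thicktime} for $\delta/2$, their shadows $\sigma_i$ satisfy $|i-j|\lesssim1+\dist(\sigma_i,\sigma_j)$. In particular (i) holds for the family of all segments.

Let $x_0,\dots,x_n$ be Bers curves at the ends of the pieces, and let $v$ lie on a chord from $x_0$ to $x_n$. For small $c>0$, the chain inequality for Gromov products (as in the construction of visual metrics \cite[III.H.3]{BH}) gives
$$1=e^{-c(x_0|x_n)_v}\lesssim\sum_ie^{-c(x_{i-1}|x_i)_v}\lesssim\sum_ie^{-c\dist(v,\sigma_i)}.$$
The last step uses (ii) for the pieces. Only $O(1+\rho)$ of the $\sigma_i$ come within $\rho$ of $v$, so $\min_i\dist(v,\sigma_i)$ is bounded. Thus (ii) holds for all segments, and Lemmas~\ref{criterion} and~\ref{conseq} complete the induction.
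\end{proof}

\section{Optimal bounds for geometry and combinatorics}\label{bounds}

We return to a geodesic $\g$ as in the introduction. The threshold $A$ is taken large compared with the constants found so far.

\begin{proof}[Proof of Theorem~\ref{length}]
We drop the subscript $\gamma$ from $m,D,H,P$. If $m\ge\ep_0$, then (\ref{ends}) and Theorem~\ref{tame} show that $D$ is bounded and $H=1$, and there is nothing to prove. Otherwise apply Section~\ref{local} to the interval $I_\gamma$ on which $\gamma$ is short. At both its ends $\ell_\gamma=\ep_0$. We claim that
\begin{equation}\label{three}
D=|\Theta|+O(N),\qquad H\lesssim N,\qquad T\lesssim P.
\end{equation}

The first estimate follows from (\ref{ends}), Theorem~\ref{tame}(1) and Proposition~\ref{periods}.

For the second, let $Y$ contribute to $H$. Then $I_Y\subset I_\gamma$, and $Y$ makes bounded progress outside $I_Y$ and within each of the $N$ intervals of Proposition~\ref{periods}. Since $A$ is large, $d_Y(\nu^-,\nu^+)$ is at most a constant times the number of cut points in $I_Y$. Each cut point lies in boundedly many $I_Y$, because the short curves at that time form a multicurve.

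For the third, $d_Y(I_\gamma)$ is bounded if $\gamma$ cuts $Y$. For other non-annular $Y$ it is at most $d_Y(\nu^-,\nu^+)+O(1)$, by Theorem~\ref{tame}(2). Now apply (P2) with threshold $2A$.

Proposition~\ref{periods} and (\ref{three}) give $D+H\lesssim1/m$. They also show that $x=H\sqrt m$ satisfies
$$x^2\lesssim\log(2+xP/H)\le\log(2+x)+\log(P/H).$$
Hence $x^2\lesssim\log(2P/H)$, which completes the left inequality.

Along any sequence with $mP^2\to0$ we have $mT^2\to0$ and $N\lesssim m^{-1/2}$. So $mD\to\kappa$, by (\ref{three}) and Proposition~\ref{twist}(2). In particular $m(D+P^2)$ cannot tend to $0$, which is the right inequality. Finally, if $D/P^2\to\infty$ then $m\lesssim1/D$, so $mP^2\to0$ and again $mD\to\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thick}]
We have $D_\gamma\le K_0$, and $P_\gamma\lesssim K_1\cdots K_{\xi-1}$ by (\ref{ends}) and Lemma~\ref{count}. Apply the right inequality of Theorem~\ref{length} to every curve.
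\end{proof}

\begin{proof}[Proof of Theorem~\ref{comb}]
Theorem~\ref{length} gives $K\lesssim1/\ep$, so $P_\gamma\lesssim\ep^{1-\xi}$ by Lemma~\ref{count}. For each curve that becomes short, Proposition~\ref{periods} and (\ref{three}) now give
$$H_\gamma\lesssim N\lesssim\sqrt{\log(2+1/\ep)/\ep}.$$
This bounds the non-annular coefficients, and shows that $D_\gamma=|\Theta|+o(1/\ep)$. If $m_\gamma\ge\sqrt\ep$ then $|\Theta|\lesssim\ep^{-1/2}$. Otherwise Proposition~\ref{twist}(1) gives $|\Theta|\le(\kappa+o(1))/m_\gamma\le(\kappa+o(1))/\ep$.
\end{proof}

\section{Geodesics attaining the bounds}\label{examples}

In this section we prove Theorem~\ref{sharp}. Fix $X\in\Teich(S)$ in the thick part allowed for endpoints. We repeatedly use the fact that a pseudo-Anosov map of a subsurface translates its curve complex a positive distance \cite{MM1}.

\subsection{Closed geodesics}

We may assume that every $n_j$ exceeds a large constant. For $\xi\ge2$, choose a curve $\gamma$ and subsurfaces
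$$W_1\subset\dots\subset W_{\xi-1}\subset W_\xi=S,$$
where $W_j$ has complexity $j$ and $\gamma\subset\partial W_j$ for $j<\xi$. To do so, cut successively along a nonseparating curve, or along a curve cutting off a pair of pants, always keeping one side of the first curve $\gamma$. For $\xi=1$, let $W_0$ be the annulus about any curve $\gamma$, and $W_1=S$.

\head{The basic step.}
Let $W=W_{j+1}$, and let $\beta$ be the curve of $\partial W_j$ that is non-peripheral in $W$. Fix $f$ supported on $W$ with $d_W(\beta,f\beta)$ a large constant. Let $\phi$ be supported on $W_j$, with $d_{W_j}(X,\phi X)$ sufficiently large. Put $\psi=\phi f$ and $\beta_i=\psi^i\beta$. Then
$$d_{W_j}(\beta_{-1},\beta_1)=d_{W_j}(f^{-1}\beta,\phi f\beta)$$
is large. By (P1), geodesics of $\CC(W)$ from $\beta_{i-1}$ to $\beta_{i+1}$ pass through $\beta_i$. So the $\beta_i$ are widely spaced along a uniform quasi-geodesic, and no two of them miss the same subsurface of $W$.

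The curve $\beta_i$ has bounded length on $\psi^iX$ and on $\psi^i\phi X$. All coefficients between $\psi^i\phi X$ and $\psi^{i+1}X$ are bounded. By (P1), for a given $Y\subsetneq W$ only boundedly many of these steps need be counted. Hence for $a<b$ we have $d_W(\psi^aX,\psi^bX)\asymp b-a$, and for $Y\subsetneq W$ other than a boundary annulus,
\begin{equation}\label{step}
d_Y(\psi^aX,\psi^bX)=
\begin{cases}
d_{\psi^{-i}Y}(X,\phi X)+O(1)&\text{if $\beta_i$ misses $Y$, $a\le i<b$,}\\
O(1)&\text{if there is no such $i$.}
\end{cases}
\end{equation}
The constants do not depend on $\phi$.

\head{Iteration.}
Let $\phi_1$ be the $n_1$th power of a fixed pseudo-Anosov map of $W_1$, and put $\phi_{j+1}=(\phi_jf)^{n_{j+1}}$ for $j+1<\xi$. At each stage, compose $\phi_j$ with Dehn twists about $\partial W_j$ so that the coefficients of $(X,\phi_jX)$ at these curves are bounded. This changes the other coefficients boundedly. By induction and (\ref{step}), the pair $(X,\phi_jX)$ has these properties.
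\begin{itemize}
\item Its coefficients of complexity $i$ are $O(n_i)$ for $1\le i\le j$, and all others are bounded.
\item Its coefficient at $W_i$ is $\asymp n_i$ for $1\le i\le j$.
\item At least $n_2\cdots n_j$ distinct translates of $W_1$ have $\gamma$ in their boundary and have coefficient $\asymp n_1$.
\end{itemize}

Finally, apply the basic step in $W=S$ to $\phi=\tau_\gamma^{n_0}\phi_{\xi-1}$, where $\tau_\gamma$ is the Dehn twist and $\phi_0$ is the identity. The resulting $\psi$ has unbounded orbits in $\CC(S)$. So it is pseudo-Anosov, and it has an axis in $\Teich(S)$ \cite{DW}. The ending laminations of the axis are the limits of the $\beta_i$, so (\ref{step}) describes their coefficients.

We find $K_j\asymp n_j$, $D_\gamma=n_0+O(1)$, and $H_\gamma\gtrsim n_1\cdots n_{\xi-1}\gtrsim P_\gamma$, the last by Lemma~\ref{count}. Theorems~\ref{length} and~\ref{thick} give part (1).

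Now fix $n_1,\dots,n_{\xi-1}$ and let $n_0\to\infty$. All the $P_\beta$ are bounded, and so are the $D_\beta$ except at the curves $\psi^i\gamma$. By Theorem~\ref{length}, these curves have least length $(\kappa+o(1))/n_0$, and all others have length bounded below. This gives part (2).

\subsection{The logarithm}

For part (3) we arrange that the geometry near $\partial W$ changes at about $\log n$ different speeds, while the rapid motion takes place away from $\partial W$.

\head{The construction.}
Since $\xi\ge5$, some curve $\gamma$ bounds a subsurface $W$ that is a five-punctured disk or a one-holed surface of genus two. View $W$ as a neighborhood of a chain $c_1,\dots,c_4$ of arcs between punctures, or of curves, respectively. Let $V$, $V'$ and $F$ be neighborhoods of $c_1\cup c_2\cup c_3$, of $c_2\cup c_3\cup c_4$, and of $c_2\cup c_3$. Cut $V$ and $V'$ along a curve of $F$, and let $U$ and $U'$ be the resulting components of complexity one. Then $F$ and $U$ overlap and fill $V$, and $\partial V\subset\partial U$. The same holds for $F,U',V'$. Together $V$ and $V'$ fill $W$, but neither has $\gamma$ in its boundary.

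Let $Z_i$ be the periodic sequence $F,U,F,U',\dots$, and let $f_i$ be a periodic sequence of pseudo-Anosov maps supported on the $Z_i$. For large $k$ put
$$n=4^k,\qquad L=nk,\qquad b_i=\lfloor n2^{-i/n}\rfloor\quad(1\le i\le L).$$
Thus $\sqrt n\le b_i\le n$ and $\sum_{l\ge i}b_l\lesssim nb_i$. Set $\psi_i=f_1^{b_1}\cdots f_i^{b_i}$, $X_i=\psi_iX$ and $Y_i=\psi_iZ_i$. Let $\g$ be the segment from $X_0=X$ to $X_L$. We will show that
\begin{equation}\label{goal}
d_W(X_0,X_L)\asymp n\log n,\qquad 1/\ep\lesssim n^2\log n .
\end{equation}
Together with Theorem~\ref{comb}, this proves part (3).

\head{The coefficients.}
We follow the method of \cite{CLM}. Consecutive $Y_i$ overlap, and $d_{Y_i}(\partial Y_{i-1},\partial Y_{i+1})\asymp b_i$ is large. Behrstock's inequality \cite{Beh} bounds $\min\{d_Y(\alpha,\partial Z),d_Z(\alpha,\partial Y)\}$ for overlapping $Y,Z$ cut by $\alpha$. By induction on $|i-l|$, it shows that any two $Y_i,Y_l$ overlap, and that $\pi_{Y_i}(\partial Y_l)$ is boundedly close to $\pi_{Y_i}(\partial Y_{i-1})$ for $l<i$, and to $\pi_{Y_i}(\partial Y_{i+1})$ for $l>i$.

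So a curve missing two of the $Y_i$ misses all those between them. A curve missing four consecutive ones misses $W$, because $f_i$ fixes the curves missing $Z_i$. Hence a curve that cuts $W$ misses at most three of the $Y_i$. By (P1), a geodesic of $\CC(W)$ from $\partial Y_a$ to $\partial Y_b$ has a vertex missing each intermediate $Y_i$. The sequence $\partial Y_i$ is therefore a uniform quasi-geodesic, and as before only boundedly many steps need be counted for a given $Y\subsetneq W$.

It follows that for $a<b$,
$$d_W(X_a,X_b)\asymp b-a,\qquad d_{Y_i}(X_a,X_b)\asymp b_i\quad(a<i\le b),$$
and that all other non-annular coefficients are bounded. The annular coefficients are $O(n)$, except that $d_\gamma\lesssim L$. For the last bound, note that $V$ and $V'$ are each missed by a curve crossing $\gamma$, so each step changes $\pi_\gamma$ boundedly.

This proves the first half of (\ref{goal}). If $\beta$ cuts $W$, then $D_\beta,P_\beta\lesssim n$, and $1/m_\beta\lesssim n^2$ by Theorem~\ref{length}. It remains to consider curves that miss $W$.

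\head{The itinerary.}
Let $[t_0,t_L]$ be the domain of $\g$, and fix a large constant $C$. For $0<i<L$, let $t_i$ be the first integer time at which $\pi_{Y_{i+1}}(\g)$ is at least $C$ from its initial value. By Theorem~\ref{tame}(1), $\partial Y_{i+1}$ is short at time $t_i$. It cuts $W$ and every other $Y_l$. So Theorem~\ref{tame}(2) and (P2) show that $d(\g(t_i),X_i)$ is bounded. In particular the $t_i$ increase, and $t_i-t_{i-1}\asymp b_i$.

On $[t_{i-1},t_i]$ only $Y_i$ makes unbounded non-annular progress, so by (P2) it does so at a linear rate. Fix a small $\delta>0$. Theorem~\ref{tame}, Proposition~\ref{periods} and convexity show that
\begin{equation}\label{middle}
\ell_{\partial Y_i}=o(1)\quad\text{on }[t_{i-1}+\delta b_i/2,\ t_i-\delta b_i/2],\quad\text{as }n\to\infty.
\end{equation}

\begin{lemma}\label{slow}
Let $1<i<L$, and let $\beta$ miss $W$ and be short at a time $t\in[t_{i-1},t_i]$. If $\delta$ is small and $n$ is large, the Bers pants adjacent to $\beta$ at time $t$ have boundary lengths at most $L_S+2$ throughout $[t-\delta^2b_i,\,t+\delta^2b_i]$.
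\end{lemma}

\begin{proof}
The constants in this proof are independent of $\delta$. If $t$ is within $\delta b_i$ of $t_l$, where $l=i-1$ or $i$, let $J=[t_{l-1},t_{l+1}]$ and let $G$ be the subsurface filled by $Y_l$ and $Y_{l+1}$. Otherwise let $J=[t_{i-1},t_i]$ and $G=Y_i$.

We claim that $d(\g(t),\St_{\partial G})=O(\delta)$. In the second case this follows from (\ref{middle}). In the first case, each $\alpha\subset\partial G$ lies in $\partial Y_l$ or $\partial Y_{l+1}$, so it has length $o(1)$ at one of the times $t_l\pm\delta b_i$. The function $d(\g,\St_\alpha)$ is convex and bounded on $J$, so its slope near $t_l$ is $O(1/b_i)$. The claim follows from (W3) and (W4).

The stratum $\St_{\partial G}$ is a union of parallel convex leaves $\overline{\Teich(G)}\times\{\text{point}\}$, and mapping classes supported on $G$ preserve each leaf. So the two ends of $\g|_J$, and hence all of $\g(J)$, are boundedly close to a single leaf. Choose a leaf $\Lambda$ within $O(\delta)$ of $\g(t)$. Then $d(\g,\Lambda)$ is convex and bounded on $J$. Since $\dist(t,\partial J)\ge\delta b_i$, this function is $O(\delta)$ within $\delta^2b_i$ of $t$.

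At time $t$ the curves of $\partial G$ are short, and $\beta$ is not among them. So the Bers pants adjacent to $\beta$ lie outside $G$, and their boundary lengths are constant on $\Lambda$. By (W3) these lengths change by $O(\delta)$ on the stated interval.
\end{proof}

\head{Conclusion.}
Let $\beta$ miss $W$, and apply Section~\ref{local} to the interval $I_\beta$. On each interval of Lemma~\ref{slow}, the functions $\ell_{\eta^\pm}$ of Lemma~\ref{var}(2) are convex and bounded. So their second derivatives have integral $O(1/b_i)$ over its middle half. Hence
$$\int_{I_\beta\cap[t_{i-1},t_i]}Q\,dt\lesssim1/b_i\qquad(1<i<L).$$
On the same set $\dist(t,\partial I_\beta)\le t_L-t\lesssim nb_i$. For $i=1$ and $i=L$ we use $Q\lesssim1$ and $\dist(t,\partial I_\beta)\lesssim n$. Altogether
$$\int_{I_\beta}\dist(t,\partial I_\beta)\,Q\,dt\lesssim nL+n^2\lesssim n^2\log n .$$

Suppose that $m_\beta\,n^2\log n\to0$ for a sequence of such curves. Proposition~\ref{twist}(3) gives $|\Theta|\gtrsim1/m_\beta$. Since $T\lesssim n^2$, Proposition~\ref{periods} gives $N=o(1/m_\beta)$. By (\ref{three}), $D_\beta\gtrsim1/m_\beta$, which contradicts $D_\beta\lesssim n\log n$. This proves (\ref{goal}), and with it Theorem~\ref{sharp}.\qed

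\begin{thebibliography}{BKMM}
\small

\bibitem[Ahl]{Ahl} L.~Ahlfors. Some remarks on Teichm\"uller's space of Riemann surfaces. {\em Ann. of Math.} {\bf 74}(1961), 171--191.

\bibitem[AB]{AB} L.~Ahlfors and L.~Bers. Riemann's mapping theorem for variable metrics. {\em Ann. of Math.} {\bf 72}(1960), 385--404.

\bibitem[Beh]{Beh} J.~Behrstock. Asymptotic geometry of the mapping class group and Teichm\"uller space. {\em Geom. Topol.} {\bf 10}(2006), 1523--1578.

\bibitem[BKMM]{BKMM} J.~Behrstock, B.~Kleiner, Y.~Minsky, and L.~Mosher. Geometry and rigidity of mapping class groups. {\em Geom. Topol.} {\bf 16}(2012), 781--888.

\bibitem[BH]{BH} M.~Bridson and A.~Haefliger. {\em Metric Spaces of Non-Positive Curvature}. Springer, 1999.

\bibitem[Br]{Br} J.~Brock. The Weil-Petersson metric and volumes of 3-dimensional hyperbolic convex cores. {\em J. Amer. Math. Soc.} {\bf 16}(2003), 495--535.

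\bibitem[BMM1]{BMM1} J.~Brock, H.~Masur, and Y.~Minsky. Asymptotics of Weil-Petersson geodesics I: ending laminations, recurrence, and flows. {\em Geom. Funct. Anal.} {\bf 19}(2010), 1229--1257.

\bibitem[BMM2]{BMM2} J.~Brock, H.~Masur, and Y.~Minsky. Asymptotics of Weil-Petersson geodesics II: bounded geometry and unbounded entropy. {\em Geom. Funct. Anal.} {\bf 21}(2011), 820--850.

\bibitem[CLM]{CLM} M.~Clay, C.~Leininger, and J.~Mangahas. The geometry of right-angled Artin subgroups of mapping class groups. {\em Groups Geom. Dyn.} {\bf 6}(2012), 249--278.

\bibitem[DW]{DW} G.~Daskalopoulos and R.~Wentworth. Classification of Weil-Petersson isometries. {\em Amer. J. Math.} {\bf 125}(2003), 941--975.

\bibitem[GM]{GM} V.~Gadre and C.~Matheus. Cusp excursions of random geodesics in Weil-Petersson type metrics. {\tt arXiv:1709.06355}.

\bibitem[Ham]{Ham} U.~Hamenst\"adt. Teichm\"uller flow and Weil-Petersson flow. {\tt arXiv:1505.01113}.

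\bibitem[Kla]{Kla} E.~Klarreich. The boundary at infinity of the curve complex and the relative Teichm\"uller space. {\em Groups Geom. Dyn.} {\bf 16}(2022), 705--723.

\bibitem[MM1]{MM1} H.~Masur and Y.~Minsky. Geometry of the complex of curves I: hyperbolicity. {\em Invent. Math.} {\bf 138}(1999), 103--149.

\bibitem[MM2]{MM2} H.~Masur and Y.~Minsky. Geometry of the complex of curves II: hierarchical structure. {\em Geom. Funct. Anal.} {\bf 10}(2000), 902--974.

\bibitem[Min]{Min} Y.~Minsky. Extremal length estimates and product regions in Teichm\"uller space. {\em Duke Math. J.} {\bf 83}(1996), 249--286.

\bibitem[MiMo]{MiMo} Y.~Minsky and B.~Modami. Bottlenecks for Weil-Petersson geodesics. {\tt arXiv:2001.11476}.

\bibitem[Mod]{Mod} B.~Modami. Prescribing the behavior of Weil-Petersson geodesics in the moduli space of Riemann surfaces. {\em J. Topol. Anal.} {\bf 7}(2015), 543--676.

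\bibitem[OW]{OW} K.~Obitsu and S.~Wolpert. Grafting hyperbolic metrics and Eisenstein series. {\em Math. Ann.} {\bf 341}(2008), 685--706.

\bibitem[Raf]{Raf} K.~Rafi. A characterization of short curves of a Teichm\"uller geodesic. {\em Geom. Topol.} {\bf 9}(2005), 179--202.

\bibitem[Sc]{Sc} P.~Scott. Subgroups of surface groups are almost geometric. {\em J. London Math. Soc.} {\bf 17}(1978), 555--565.

\bibitem[Wol1]{Wol1} S.~Wolpert. Geodesic length functions and the Nielsen problem. {\em J. Diff. Geom.} {\bf 25}(1987), 275--296.

\bibitem[Wol2]{Wol2} S.~Wolpert. Geometry of the Weil-Petersson completion of Teichm\"uller space. In {\em Surveys in Differential Geometry VIII}, pages 357--393. Int. Press, 2003.

\bibitem[Wol3]{Wol3} S.~Wolpert. Behavior of geodesic-length functions on Teichm\"uller space. {\em J. Diff. Geom.} {\bf 79}(2008), 277--334.

\bibitem[Wol4]{Wol4} S.~Wolpert. Understanding Weil-Petersson curvature. {\tt arXiv:0809.3699}.

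\end{thebibliography}
\end{document}
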